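\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Hi}{\mathsf{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{The 't Hooft meson spectrum as a universal scaling limit\\ of two-dimensional lattice gauge models}
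\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We couple two-dimensional $U(N)$ lattice gauge theory to Wilson quarks, and we study its meson correlation functions when $N$ tends to infinity and then the mesh tends to zero.

We prove that, for every positive quark mass and coupling, these functions converge to a limit which is the same for the Wilson, Manton and Villain actions. The limit is a discrete sum of relativistic one-particle contributions, and the squared masses are exactly the eigenvalues of the integral operator found by 't Hooft in 1974. For the conserved current we also identify all the residues. The proof uses no Feynman diagrams. Along the way, we derive the equal-time equations of Bars and Green from the lattice, and we prove that they are Lorentz covariant and have the same spectrum as the equation of 't Hooft.\\ \\
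Keywords: Bars--Green equations, confinement, free probability, lattice gauge theory, master field, meson spectrum, scaling limit, 't Hooft model, universality.
\end{abstract}

\tableofcontents

\section{Introduction}

A Euclidean gauge theory with quarks has two fields: a connection $A$ with structure group $U(N)$, and a spinor $\psi$ with $N$ colours. It is formally described by the weight
\[
\exp\Big(-\frac{N}{2\lambda}\int |F_A|^2-\int\bar\psi\,(D_A+m)\,\psi\Big),
\]
where $F_A$ is the curvature, $D_A$ the Dirac operator, $\lambda>0$ the coupling and $m>0$ the quark mass. There are two questions to ask about such a weight.
\begin{itemize}
\item Do its lattice approximations converge, to a limit independent of the approximation?
\item Which particles does the limit describe, and what are their masses?
\end{itemize}
The second question is answered by two-point functions. A particle of mass $M$ contributes a term $e^{-t\sqrt{P^2+M^2}}$ to a two-point function at time $t$ and spatial momentum $P$, whereas a pair of unbound quarks contributes a continuum of such terms. Confinement predicts that the quark continuum is absent, and that bound states, the mesons, appear instead.

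In dimension two and without quarks, the first question is well understood. The Yang--Mills measure was constructed in \cite{Driver,GKS,Sengupta,LevyPhD} and realized as a random distribution in \cite{Chevyrev}. Its universality was proved by Chevyrev and Shen \cite{CS} on the torus and by Dang and Nohra \cite{DN} on all compact surfaces; see also \cite{LN}. However, this theory has no particles. Results with matter fields include \cite{BFS,KK,FMR} and the recent construction of the non-Abelian Yang--Mills--Higgs measure \cite{BCHZ}. They concern existence, and do not compute a spectrum.

In the physics literature, the second question was answered for $N=\infty$ by 't Hooft \cite{tH}. By summing planar diagrams in the light-cone gauge, he found that the meson masses are given by the eigenvalue problem
\begin{equation}\label{eq:tH}
M^2\varphi(x)=\frac{m^2-\lambda/\pi}{x(1-x)}\,\varphi(x)-\frac{\lambda}{\pi}\ \mathrm{p.f.}\!\int_0^1\frac{\varphi(y)}{(x-y)^2}\,\dd y,\qquad 0<x<1 .
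\end{equation}
This has been the basic solvable example of confinement ever since. Correlation functions were computed in the same way by Callan, Coote and Gross \cite{CCG}. Bars and Green \cite{BG} obtained different equations in the axial gauge, and argued that they are Lorentz covariant and reduce to \eqref{eq:tH} at infinite momentum. This has been confirmed numerically \cite{JLLX}. There are three obstacles to making these computations rigorous:
\begin{itemize}
\item the light-cone gauge is not available for Euclidean connections, and the result depends on how the singular gluon propagator is interpreted \cite{Wu};
\item the sum over diagrams is formal;
\item in the axial gauge the vacuum is not explicit, and Lorentz invariance is hidden.
\end{itemize}

On the mathematical side, the operator in \eqref{eq:tH} was studied in \cite{FT,Hil}. The large $N$ limit of the pure gauge field, called the master field, was constructed following a programme of Singer \cite{Singer}, on the plane in \cite{AS,LevyMF} and on closed surfaces in \cite{DNo,DL,Dah}. To our knowledge, it has not been proved that quarks coupled to this field have the spectrum \eqref{eq:tH}. This is the purpose of the present article.

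\subsection{Contribution of the paper}

\paragraph{The lattice model.} Let $\Lambda$ be a rectangle in $a\Z^2$, with points $z=(t,x)$. A gauge field assigns $U_\nu(z)\in U(N)$ to the edge from $z$ to $z+ae_\nu$, for $\nu=0,1$. For $\psi:\Lambda\to\CC^2\otimes\CC^N$, extended by zero, put $(S_\nu\psi)(z)=U_\nu(z)\psi(z+ae_\nu)$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and set $\gamma_0=\sigma_3$, $\gamma_1=\sigma_2$, $\Gamma^\pm_\nu=\frac12(1\pm\gamma_\nu)$ and $\Gamma^\pm=\Gamma_0^\pm$. The Wilson--Dirac operator is
\begin{equation}\label{eq:Dirac}
\Dir=2+am-\sum_{\nu=0,1}\big(\Gamma_\nu^-S_\nu+\Gamma_\nu^+S_\nu^*\big).
\end{equation}
We take two flavours $\psi^u,\psi^d$ of Grassmann fields, and we denote by $\ip{\cdot}_{N,\Lambda}$ the normalized expectation for the weight
\[
\exp\big(-\bar\psi^u\Dir\psi^u-\bar\psi^d\Dir\psi^d\big)\prod_{\text{faces }F}\rho^N_{\lambda a^2}\big(\Hol(\partial F)\big)\,\dd U .
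\]
Here $\rho^N_s$ is the Wilson, Manton or Villain action, or any action with the property $(H)$ of Section~\ref{ss:H}. No counterterm is added.

The lattice versions of $\psi$ and $\bar\psi\gamma_0$ adapted to the transfer matrix are
\[
\Psi(z)=\Gamma^+\psi(z)+\Gamma^-U_0(z)\psi(z+ae_0),\qquad
\bar\Psi(z)=\bar\psi(z+ae_0)U_0(z)^*\Gamma^+-\bar\psi(z)\Gamma^- .
\]
A meson observable consists of a quark and an antiquark joined by a straight Wilson line:
\[
O^{ud}_w(t,x)=\sum_{y\in a\Z}\bar\Psi^u(t,x)\,w_a(x-y)\,\Hol\big((t,x)\to(t,y)\big)\,\Psi^d(t,y).
\]
The \emph{profile} $w$ is either an element of $C_c^\infty(\R,M_2(\CC))$, in which case $w_a=aw$, or the Dirac mass $\delta_0$, in which case $w_a=1_{\{0\}}$. The second choice gives the time component of the conserved flavour current. For $t>0$ in $a\Z$ and $P\in\R$, we set
\begin{equation}\label{eq:Ca}
C^a_{w,w'}(t,P)=\frac1a\sum_{x\in a\Z}e^{-iPx}\lim_{\Lambda\uparrow a\Z^2}\ \lim_{N\to\infty}\frac1N\big\langle O^{ud}_w(t,x)\,O^{du}_{w'}(0,0)\big\rangle_{N,\Lambda}.
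\end{equation}

\paragraph{A universal scaling limit.} The 't Hooft operator $\mathbf M^2$ is the self-adjoint operator on $L^2(0,1)$ associated with the closed form
\begin{equation}\label{eq:q}
q(\varphi)=m^2\int_0^1\frac{|\varphi(x)|^2}{x(1-x)}\,\dd x+\frac{\lambda}{2\pi}\int_0^1\!\!\int_0^1\frac{|\varphi(x)-\varphi(y)|^2}{(x-y)^2}\,\dd x\,\dd y
\end{equation}
on the domain $\{q<\infty\}$. On $C_c^\infty(0,1)$ it acts as the right-hand side of \eqref{eq:tH}. The form $q$ is equivalent to the squared $H^{1/2}(\R)$ norm of the extension of $\varphi$ by zero. Hence $C_c^\infty(0,1)$ is a form core, and $\mathbf M^2$ has a real orthonormal eigenbasis $(\varphi_n)_{n\geq0}$, with eigenvalues $4m^2\leq M_0^2\leq M_1^2\leq\cdots\to\infty$. Our main result is the following.

\begin{thm}[The meson spectrum of lattice gauge theories]\label{thm:main}
Let $m>0$, $\lambda>0$ and $P\in\R$, and assume that the action has the property $(H)$. For all profiles $w,w'$, the limits in \eqref{eq:Ca} exist. As $a\to0$, the measures $a\sum_{t>0}C^a_{w,w'}(t,P)\,\delta_t$ converge, as distributions on $(0,\infty)$, to the function
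\[
C_{w,w'}(t,P)=\sum_{n\geq0}\ell_{n,P}(w)\,\ell'_{n,P}(w')\,e^{-t\sqrt{P^2+M_n^2}} .
\]
The coefficients do not depend on the action. Each of the two families of linear forms $(\ell_{n,P})_{n}$ and $(\ell'_{n,P})_n$ on $C_c^\infty(\R,M_2(\CC))$ is linearly independent, so that every mass $M_n$ does occur. For the conserved current,
\begin{equation}\label{eq:current}
C_{\delta_0,\delta_0}(t,P)=\frac{P^2}{2\pi}\sum_{n\geq0}\Big(\int_0^1\varphi_n\Big)^2\,\frac{e^{-t\sqrt{P^2+M_n^2}}}{\sqrt{P^2+M_n^2}} .
\end{equation}
\end{thm}

Let us add three comments.
\begin{itemize}
\item The limit has a mass gap and no quark continuum. The Fourier transform of the even extension of \eqref{eq:current}, at frequency $\xi$, is $\frac{P^2}{\pi}\ip{1,(\mathbf M^2+\xi^2+P^2)^{-1}1}$. This is the rotation covariant vacuum polarization predicted in \cite{CCG}.
\item There is no restriction on $m^2/\lambda$. For light quarks, the potential in \eqref{eq:tH} is attractive at the end points and a boundary condition has to be chosen. The theorem shows that the lattice selects \eqref{eq:q}.
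\item The limit $N\to\infty$ is taken first, the surface is the plane, and the two flavours have equal masses. We make no claim about the continuum theory at finite $N$.
\end{itemize}

\paragraph{The vacuum.} Our starting point is the one of \cite{Driver} and \cite[Sections 2 and 9]{DN}: in an axial gauge, the lattice field is a family of independent random walks on the group, one for each strip. At $N=\infty$ the walks become free. We encode the quark propagator in the projection onto those solutions of the Dirac equation which decay in the future, and we use freeness to derive a closed nonlinear equation for the average of this projection. Write $\kappa=\lambda/4$, and $\D=\sqrt{-\partial_p^2}$ for functions of a momentum $p\in\R$.

\begin{proposition}[Scaling limit of the vacuum]\label{prop:vac}
There are smooth functions $\theta:\R\to(-\frac\pi2,\frac\pi2)$ and $E:\R\to\R$, independent of the action, which solve the gap equation
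\begin{equation}\label{eq:gap}
(E+\kappa\D)\,e^{i\theta}=m+ip,
\end{equation}
and such that the Fourier transform of the equal-time propagator
\[
x\mapsto\lim_{\Lambda}\lim_N N^{-1}\big\langle\Tr_{\CC^N}\Hol((0,0)\to(0,x))\Psi^u(0,x)\bar\Psi^u(0,0)\big\rangle_{N,\Lambda}
\]
converges locally uniformly to $\frac12\big((\cos\theta-1)\sigma_3+\sin\theta\,\sigma_1\big)$.
\end{proposition}

\paragraph{Equivalence of the equal-time and light-cone equations.} For a function $F$ of the momentum, let $F_\pm(p)=F(p_\pm)$, where $p_\pm=p\pm P/2$. Put $\alpha=\frac12(\theta_++\theta_-)$, $\delta=\frac12(\theta_+-\theta_-)$, and
\[
\cE^\beta=E_++E_-+2\kappa\,(\cos\beta\ \D\cos\beta+\sin\beta\ \D\sin\beta),\qquad\beta\in\{\alpha,\delta\}.
\]
Linearizing around the vacuum leads to the Bars--Green system
\begin{equation}\label{eq:BG}
\cE^\alpha f=\omega g,\qquad\cE^\delta g=\omega f,\qquad f,g\in L^2(\R).
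\end{equation}

\begin{thm}[Spectrum of the Bars--Green system]\label{thm:BG}
For every $P\in\R$, the positive eigenvalues of \eqref{eq:BG}, counted with multiplicity, are the numbers $\sqrt{P^2+M_n^2}$.
\end{thm}

Equations \eqref{eq:gap} and \eqref{eq:BG}, and the idea of boosting them to infinite momentum, are due to Bars and Green \cite{BG}. The description of the large $N$ theory as a flow on a space of projections is also known in physics; see \cite{Rajeev}. Our contribution is the derivation from the lattice, with estimates uniform in the mesh, and the proofs of covariance and of the infinite momentum limit.

\subsection{Structure of the paper}

In Section~\ref{s:N} we take the large $N$ limit at fixed mesh. In Section~\ref{s:est} we bound the quark propagator, losing only powers of $|\log a|$. In Section~\ref{s:HF} we derive the closed equation. Its error is a positive power of $a$, which absorbs these logarithms.

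Section~\ref{s:vac} proves Proposition~\ref{prop:vac}, and Section~\ref{s:corr} expresses the limit of the correlation functions in terms of \eqref{eq:BG}. Sections~\ref{s:boost} and~\ref{s:IMF} analyse this system, and Section~\ref{s:proof} completes the proofs. The appendices recall some harmonic analysis and list the notation.

\section{The large $N$ limit at fixed mesh}\label{s:N}

In this section we replace the random gauge field by free unitaries. Below, $c,C>0$ are constants which may depend on $m$, $\lambda$, the action, the profiles and, until Section~\ref{s:IMF}, on $P$. The mesh is small, and $A\lesssim B$ means $|A|\leq C|\log a|^CB$. We write $\ip p=(1+p^2)^{1/2}$, and $\tr$ for the trace on $\CC^2$.

\subsection{Assumption on the actions}\label{ss:H}

A family of probability densities $\rho_s^N$ on $U(N)$ has the property $(H)$ if the following holds for small $s>0$.
\begin{enumerate}
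\item The density $\rho^N_s$ is invariant under conjugation and under inversion.
\item There is a probability measure $\nu_s$ on the unit circle such that, for all $k\in\Z$ and $\eps>0$,
\[
N^{-1}\log\mathbb P_{\rho_s^N}\Big(\Big|N^{-1}\Tr U^k-\int z^k\,\dd\nu_s\Big|>\eps\Big)\xrightarrow[N\to\infty]{}-\infty .
\]
\item The measure $\nu_s$ is supported in $\{|z-1|\leq C\sqrt s\}$, and $\int z\,\dd\nu_s=1-\frac s2+O(s^{3/2})$.
\end{enumerate}

\subsection{Classical lattice gauge actions}

\paragraph{The Villain action.} This is the kernel of $e^{s\Delta/2}$ for the metric $N\Tr(X^*Y)$. The Ricci curvature is nonnegative, so $1$-Lipschitz functions are sub-Gaussian with variance $s$ \cite[Chapter 5]{BGL}. The function $N^{-1}\Tr U^k$ is $|k|/N$-Lipschitz. By \cite{Biane}, its mean converges to the $k$-th moment of a measure which has first moment $e^{-s/2}$ and is supported in $\{|\arg z|\leq2\sqrt s\}$. This gives $(H)$.

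\paragraph{The Wilson and Manton actions.} Here $\rho^N_s$ is proportional to $\exp(-\frac Ns\sum_jv(\vartheta_j))$, where $\vartheta_j\in[-\pi,\pi]$ are the eigenangles, and $v(\vartheta)$ is $1-\cos\vartheta$ or $\vartheta^2/2$. The spectral measure satisfies a large deviation principle of speed $N^2$ \cite{HP}. Up to a constant, its rate function is $s^{-1}\int v\,\dd\nu-\iint\log|z-z'|\,\dd\nu\,\dd\nu$, and it has a unique minimizer $\nu_s$. This gives item 2.

Let $u(\vartheta)=\int\log|e^{i\vartheta}-z|\,\dd\nu_s(z)$. By Frostman's conditions, $v/s-2u$ is at most some constant on the support, and at least this constant almost everywhere. For $|\vartheta|\geq\sqrt s$ and $|z|=1$, the number $\log|e^{i\vartheta}-z|$ exceeds the average of $\log|e^{i\phi}-z|$ over $|\phi|\leq\sqrt s$ by at most $\log(C|\vartheta|/\sqrt s)$. At such a point $\vartheta$ of the support we therefore have $v(\vartheta)/s\leq\frac12+2\log(C|\vartheta|/\sqrt s)$, whence $|\vartheta|\leq C\sqrt s$. Stationarity under dilations of $\vartheta$ then gives $s^{-1}\int\vartheta v'\,\dd\nu_s=1+O(s)$, and item 3 follows.

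\subsection{Quarks in the master field}

Let $(\mathcal M,\tau)$ be a von Neumann algebra with a faithful normal tracial state, containing a free family of unitaries $(u_{t,x})_{(t,x)\in a\Z^2}$ of law $\nu_{\lambda a^2}$. We also ask that it contain a standard semicircular element $\varsigma$ free from this family. Define a gauge field on $a\Z^2$ by
\begin{equation}\label{eq:axial}
U_1=1,\qquad U_0(t,x)=V_t(x),\qquad V_t(0)=1,\qquad V_t(x+a)=V_t(x)\,u_{t,x}.
\end{equation}
The formula \eqref{eq:Dirac} now defines an operator on square-summable sequences $(\psi_t)_{t\in a\Z}$ with values in $\mathfrak h=\ell^2(a\Z)\otimes\CC^2\otimes L^2(\mathcal M)$. Each $K_\nu=\Gamma^-_\nu S_\nu+\Gamma^+_\nu S^*_\nu$ is unitary. Hence $\|\Dir\psi\|\geq am\|\psi\|$, and we have the hopping expansion
\begin{equation}\label{eq:hop}
\Dir^{-1}=\sum_{k\geq0}(2+am)^{-k-1}(K_0+K_1)^k .
\end{equation}
Let $\iota_t$ be the inclusion of $\mathfrak h$ as the slice at time $t$. The propagator from $\bar\Psi$ to $\Psi$ is the operator on $\mathfrak h$ given by
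\[
G(t,t')=\big(\Gamma^+\iota_t^*+\Gamma^-V_t\,\iota^*_{t+a}\big)\,\Dir^{-1}\big(\iota_{t'+a}V_{t'}^*\Gamma^+-\iota_{t'}\Gamma^-\big).
\]
We apply $\tau$ entry by entry to matrices with entries in $\mathcal M$. This operation is a positive contraction. We also write $w_a$ for the operator of convolution by $w_a$, and we put $b=e^{iPx}w'_a$.

\begin{proposition}\label{prop:N}
The limits in \eqref{eq:Ca} exist, and
\[
C^a_{w,w'}(t,P)=-a^{-1}\tr\big[w_a\,\tau\big(G(t,0)\,b\,G(0,t)\big)\big](0,0).
\]
The propagator in Proposition~\ref{prop:vac} is $x\mapsto\tau(G(0,0))(x,0)$.
\end{proposition}

\begin{proof}
Under the pure gauge measure on $\Lambda$, put the field in the gauge \eqref{eq:axial}. The variables $u_{t,x}$ are then independent, with density $\rho^N_{\lambda a^2}$. Given their spectra, they are independent uniform conjugates of fixed matrices. Such matrices are asymptotically free, and the normalized traces of words in them are concentrated at speed $N^2$ \cite[Sections 4.4 and 5.4]{AGZ}. Together with item 2 of $(H)$, this shows that for each loop $l$ the probability that $|N^{-1}\Tr\Hol(l)-\tau(\Hol(l))|>\eps$ decays faster than any exponential in $N$.

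Integrating out the quarks produces the weight $(\det\Dir)^2$. Since $\sigma_1\Dir\sigma_1=\Dir^*$, this weight is positive, and it lies between $e^{-C_{\Lambda,a}N}$ and $e^{C_{\Lambda,a}N}$. It therefore does not change the limit of the Wilson loops. Because the two flavours are different, Wick's rule leaves one contraction, which is minus the trace of a product of two propagators. The expansion \eqref{eq:hop} converges geometrically, uniformly in $U$, $N$ and $\Lambda$, so both limits can be taken term by term. Translation invariance then moves the sum over $x$ to the second observable. The last statement is proved in the same way.
\end{proof}

The numbers $\tau(\Hol(l))$ are real, because $\nu_s$ has real moments. Being limits of lattice Wilson loops, they are invariant under translations and reflections of the lattice.

\section{Technical estimates on the quark propagator}\label{s:est}

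The expansion \eqref{eq:hop} only gives $\|G(t,t')\|\leq C/a$. We improve this to a power of $|\log a|$. The reason why this is possible is that, at $N=\infty$, small loops have holonomy close to $1$ in operator norm.

\subsection{Ellipticity up to logarithms}

\begin{proposition}\label{prop:G}
There is $c>0$ such that, for every bounded $c$-Lipschitz function $\phi:a\Z\to\R$,
\[
\|e^{\phi}\,G(t,t')\,e^{-\phi}\|\lesssim e^{-c|t-t'|}.
\]
The same bound holds when one of the $V_t$ is replaced by $1$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{lem:walk}
If $u_1,\dots,u_n$ are free, of law $\nu_{\lambda a^2}$, then $\|u_1\cdots u_n-1\|\leq Ca\sqrt n$.
\end{lemma}

\begin{proof}
We may assume $a^2n\leq1$. Realize the $u_j$ as limits in distribution of independent uniform conjugates $X_j$ of a diagonal unitary matrix of size $N$, with $\|X_j-1\|\leq Ca$ and $|N^{-1}\Tr X_j-1|\leq Ca^2$. Let $v,v'$ be unit vectors. Given $X_1,\dots,X_{j-1}$, the variable $\ip{v,X_1\cdots X_{j-1}(X_j-1)v'}$ has mean at most $Ca^2$ in modulus. By concentration on $SU(N)$, it is sub-Gaussian with variance $Ca^2/N$. Summing over $j$, we get
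\[
\mathbb P\big(|\ip{v,(X_1\cdots X_n-1)v'}|>Ca^2n+ra\sqrt n\big)\leq4e^{-cNr^2}.
\]
Let $v,v'$ run over a $\frac14$-net of the sphere with at most $9^{2N}$ points, and take for $r$ a large constant. Then $\|X_1\cdots X_n-1\|\leq Ca\sqrt n$ with probability tending to one, and this bound passes to the limit.
\end{proof}

The operator $F_n=S_0^nS_1^nS_0^{-n}S_1^{-n}$ is multiplication by the holonomy around a square of side $na$. Removing the rows of the square one at a time shows that this holonomy has the law of a product of $n^2$ free plaquette variables, or fewer if one $V_t$ is replaced by $1$. Hence $\|F_n-1\|\leq Can$. Put $\|\nabla\psi\|^2=\sum_\nu\|(1-S_\nu)\psi\|^2$. The next lemma is a dyadic argument in the spirit of \cite{Chevyrev}, but it needs no choice of gauge.

\begin{lemma}\label{lem:curv}
For every fixed $\Gamma\in M_2(\CC)$, we have $\ip{\psi,\Gamma(F_1-1)\psi}\lesssim a^2\|\psi\|^2+a\|\psi\|\|\nabla\psi\|$.
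\end{lemma}

\begin{proof}
Let $I_n=n^{-2}\ip{\psi,\Gamma(F_n-1)\psi}$. Cutting a square into four shows that $F_{2n}$ is a product of four conjugates $W_iF_nW_i^{-1}$, where $W_i$ is a word of length at most $Cn$ in the $S_\nu^{\pm1}$. Thus $F_{2n}-1$ differs from $\sum_iW_i(F_n-1)W_i^{-1}$ by at most $Ca^2n^2$ in norm. Since $\|W_i^{-1}\psi-\psi\|\leq Cn\|\nabla\psi\|$, we obtain
\[
|I_{2n}-I_n|\leq Ca^2\|\psi\|^2+Ca\|\psi\|\|\nabla\psi\| .
\]
Sum this over dyadic $n$, up to $n$ of order $1/a$, for which $|I_n|\leq Ca^2\|\psi\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:G}]
Step 1. We use a lattice Weitzenb\"ock formula, as in \cite{Neu}. Write $\Dir=am+d_0+d_1$, where $d_\nu=1-K_\nu=b_\nu+\gamma_\nu c_\nu$, with $b_\nu=1-\frac12(S_\nu+S_\nu^*)\geq0$ and $c_\nu=\frac12(S_\nu-S_\nu^*)$. Then $\|d_\nu\psi\|=\|(1-S_\nu)\psi\|$, and
\[
d_0^*d_1+d_1^*d_0=\{b_0,b_1\}+\gamma_1[b_0,c_1]+\gamma_0[b_1,c_0]-\gamma_0\gamma_1[c_0,c_1].
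\]
Moreover, with $\nabla_0=1-S_0$, we have $\{b_0,b_1\}=\nabla_0^*b_1\nabla_0+\frac12\big(\nabla_0^*[\nabla_0,b_1]+[b_1,\nabla_0^*]\nabla_0\big)$. The first term is nonnegative. All the remaining terms are finite sums of operators $\Gamma W(F_1-1)W'$, with words $W,W'$ of bounded length. Removing $W$ and $W'$ from the quadratic form costs $Ca\|\psi\|\|\nabla\psi\|$. Since $\|\Dir\psi\|\geq\|(d_0+d_1)\psi\|$ and $\|\Dir\psi\|\geq am\|\psi\|$, Lemma~\ref{lem:curv} gives
\[
\|\mathsf A\psi\|\lesssim\|\Dir\psi\|,\qquad\text{where }\mathsf A=a+|1-S_0| .
\]
The same bound holds for $\Dir^*$.

Step 2. Following Combes and Thomas \cite{CT}, let $\Dir_\Phi=e^\Phi\Dir e^{-\Phi}$, where $\Phi$ is bounded and $2c$-Lipschitz on $a\Z^2$. For small $c$ we have $\|\Dir_\Phi-\Dir\|\leq am/2$, so the bound of Step 1 holds for $\Dir_\Phi$ and for its adjoint. By interpolation, $\|\mathsf A^{1/2}\Dir_\Phi^{-1}\mathsf A^{1/2}\|\lesssim1$. Since $\iota_t^*S_0^k\iota_t=0$ for $k\neq0$,
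\[
\|\mathsf A^{-1/2}\iota_t\|^2=\frac1{2\pi}\int_{-\pi}^\pi\frac{\dd\vartheta}{a+|1-e^{i\vartheta}|}\lesssim1 .
\]
Therefore $\|\iota_t^*\Dir_\Phi^{-1}\iota_{t'}\|\lesssim1$. It remains to take for $\Phi$ a truncation of $\phi(x)+c|t-t'|$.
\end{proof}

\subsection{The transfer matrix and its stable subspaces}

We use the transfer matrix of Wilson fermions \cite{Lus}. On $e^{ipx}$, the operator $S_1$ acts as $e^{iap}$. With $B=2+am-\cos ap$, the equation $(\Dir\psi)_t=0$ reads
\begin{equation}\label{eq:slice}
\begin{pmatrix}B&\sin ap\\-\sin ap&B\end{pmatrix}\psi_t=\Gamma^+V^*_{t-a}\psi_{t-a}+\Gamma^-V_t\psi_{t+a}.
\end{equation}
After the unitary change of variables $\Psi_t=\Gamma^+\psi_t+\Gamma^-V_t\psi_{t+a}$, it becomes $\Psi_t=TV^*_{t-a}\Psi_{t-a}$, where
\begin{equation}\label{eq:T}
T=\frac1B\begin{pmatrix}1&-\sin ap\\-\sin ap&B^2+\sin^2ap\end{pmatrix}=:\tfrac12\tr T-a\,h_a(p).
\end{equation}
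This matrix is real symmetric, with determinant $1$. With $h=m\sigma_3+p\sigma_1$, we have
\begin{equation}\label{eq:ha}
|h_a-h|\leq Ca\ip p^2,\qquad|h_a'|\leq C,\qquad|h_a|\geq c\ip p\ \text{ for }|p|\leq\tfrac{3\pi}{2a}.
\end{equation}
Let $M(t,t')$ be the evolution of the recursion $\Psi_{t+a}=TV_t^*\Psi_t$ from time $t'$ to time $t$. Let $\cY_t$, respectively $\cZ_t$, be the space of data at time $t$ whose orbit is square-summable in the future, respectively in the past. A \emph{projection} $Q$ need not be orthogonal, and we write $Q^\perp=1-Q$.

\begin{lemma}\label{lem:Q}
The operator $Q_t=G(t,t)+\Gamma^+$ is the projection onto $\cY_t$ along $\cZ_t$. We have $G(t,t')=M(t,t')Q_{t'}$ for $t>t'$, and $G(t,t')=-M(t,t')Q_{t'}^\perp$ for $t<t'$. Moreover, $\re\big(\sigma_3(2Q_t-1)\big)\geq0$.
\end{lemma}

\begin{proof}
Let $\Psi_t=G(t,t')\eta$. Adding the source to \eqref{eq:slice} shows that $(\Psi_t)_{t>t'}$ is the forward orbit of $\Psi_{t'}+\Gamma^+\eta$, and that $(\Psi_t)_{t<t'}$ is the backward orbit of $\Psi_{t'}-\Gamma^-\eta$. These two vectors are $Q_{t'}\eta\in\cY_{t'}$ and $-Q^\perp_{t'}\eta\in\cZ_{t'}$. Also $\cY_{t'}\cap\cZ_{t'}=0$, because $\Dir$ is injective. This proves the first two statements.

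The matrix in \eqref{eq:slice} does not decrease norms, which means that $\ip{\Psi_t,\sigma_3\Psi_t}$ is nonincreasing along orbits. This form is therefore nonnegative on $\cY_t$ and nonpositive on $\cZ_t$. For $y\in\cY_t$ and $z\in\cZ_t$, we get $\re\ip{y+z,\sigma_3(y-z)}\geq0$.
\end{proof}

We obtain correlation functions by perturbing the recursion at one time. Consider $\Psi_{t+a}=\Theta_tTV_t^*\Psi_t$, where $\Theta_{-a}=1+\eps b$ and $\Theta_t=1$ for $t\neq-a$.

\begin{lemma}\label{lem:eps}
For complex $|\eps|\leq|\log a|^{-C}$, the two subspaces of the perturbed recursion are still complementary. With $K=\eps b(1+\eps Q_0^\perp b)^{-1}$, the corresponding projections are
\[
Q_0^\eps=Q_0-Q_0KQ_0^\perp,\qquad Q_t^\eps=Q_t+G(t,0)\,K\,G(0,t)\quad(t\neq0).
\]
They are analytic in $\eps$, and $\|e^\phi Q_t^\eps e^{-\phi}\|\lesssim1$ for $\phi$ as in Proposition~\ref{prop:G}.
\end{lemma}

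\begin{proof}
We have $\|e^\phi be^{-\phi}\|\leq C$, so the Neumann series converges in the weighted norms. The invertible operator $1+\eps bQ_0^\perp$ fixes $\cY_0$ and maps $\cZ_0$ onto $(1+\eps b)\cZ_0$. Hence $Q_0^\eps=Q_0(1+\eps bQ_0^\perp)^{-1}$, which is the first formula. Similarly, $Q_0-Q_0^\perp KQ_0$ is the projection with kernel $\cZ_0$ and range $(1+\eps Q_0^\perp b)^{-1}\cY_0=(1+\eps b)^{-1}\cY_0$. Conjugating these two projections by $M(t,0)$ gives the formula for $t>0$ and for $t<0$ respectively.
\end{proof}

\section{A closed equation at infinite $N$}\label{s:HF}

We now show that $R_t^\eps=\tau(2Q_t^\eps-1)$ obeys a closed equation. The expansion parameter is $V_t(x)-1$, which is of size $\sqrt{a|x|}$. We therefore need estimates which tolerate polynomial growth in $x$.

Cut $a\Z$ into consecutive blocks of $\lceil1/a\rceil$ sites, with indicator functions $1_i$, $i\in\Z$. For a matrix $K$ indexed by $a\Z$, we write $K=O(a^r)$ if there are $k$ and $c>0$ such that
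\[
\|1_iK1_j\|\lesssim a^r\ip j^ke^{-c|i-j|}.
\]
These bounds can be multiplied, and they are preserved by $\tau$. They are also preserved by
\[
(\D K)(x,y)=|x-y|\,K(x,y).
\]
Indeed, the kernel $(L-|x-y|)_+$ is positive definite, so it is a Schur multiplier of norm $L$. Taking $L=C\ip{i-j}$, we see that $\D$ has norm at most $2L$ on the block $(i,j)$. By Lemmas~\ref{lem:walk} and~\ref{lem:eps}, we have $V_t-1=O(a^{1/2})$ and $Q_t^\eps=O(1)$.

\begin{proposition}\label{prop:HF}
Uniformly in $t$ and in $\eps$ as in Lemma~\ref{lem:eps}, we have $(R_t^\eps)^2=1$ and
\begin{equation}\label{eq:HF}
(\Theta_tT)^{-1}R^\eps_{t+a}\,\Theta_tT=R_t^\eps+\kappa a\,[\D R_t^\eps,R_t^\eps]+O(a^{3/2}).
\end{equation}
\end{proposition}

The first identity says that the average of our projection is again a projection. It is the large $N$ form of the Gauss law. We prove it by an infinitesimal rotation, as in Voiculescu's liberation process \cite{Voi}.

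\begin{lemma}[Gauss law]\label{lem:Gauss}
The projection $Q=Q_t^\eps$ satisfies $\tau(Q)\tau(Q^\perp)=0$. The same holds when $V_t$ is replaced by $1$.
\end{lemma}

\begin{proof}
Let $u=e^{ir\varsigma}$ with $r$ real and small, and replace $V_{t'}$ by $uV_{t'}u^*$ for all $t'<t$. The new plaquette variables have the same joint law as the old ones, and they are still free from $\varsigma$. The entries of the new projection $Q'$ belong to the algebra that they generate, so $\tau(\varsigma Q')=0$.

On the other hand, $u$ commutes with $T$ and $b$. The forward subspace at time $t$ is thus unchanged, and the backward subspace is multiplied by $u$. Hence $Q'=Q(1+(u-1)Q^\perp)^{-1}$. Differentiating at $r=0$ gives $\tau(\varsigma Q\varsigma Q^\perp)=0$. By freeness, the left-hand side is $\tau(Q)\tau(Q^\perp)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:HF}]
Step 1. Put $W=V_t^*$ and $\zeta=W-1$. Let $Q_-=Q_t^\eps$ and $Q_+=WQ_-W^{-1}$, so that the left-hand side of \eqref{eq:HF} is $\tau(2Q_+-1)$. Let $Q$ be the projection at time $t$ for the recursion in which $V_t$ is replaced by $1$, and call $\cY$ its range and $\cZ$ its kernel. The entries of $Q$ are free from those of $W$.

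The operator $Q_+$ projects onto $\cY$ along $W\cZ$, and $Q_-$ projects onto $W^*\cY$ along $\cZ$. This gives the exact identities
\[
Q_+=Q-Q_+\zeta Q^\perp,\qquad Q_-=Q+Q_-^\perp\zeta^*Q .
\]
We iterate them and use $\zeta+\zeta^*=-\zeta^*\zeta=O(a)$ in the quadratic terms:
\[
Q_+=Q-Q(\zeta+\zeta Q^\perp\zeta^*)Q^\perp+O(a^{3/2}),\qquad
Q_-=Q+Q^\perp(\zeta^*+\zeta Q\zeta^*)Q+O(a^{3/2}).
\]

Step 2. By freeness and $(H)$, we have $\tau(W(x)W(y)^*)=e^{-r_a|x-y|}$, where $|r_a-2\kappa a|\leq Ca^2$. Therefore $\tau(\zeta)=\tau(\zeta^*)=-2\kappa a|x|+O(a^2)$. For a matrix $Y=O(1)$ with entries in $M_2(\CC)$, expanding the exponentials gives
\[
\tau(\zeta Y\zeta^*)=e^{-r_a\D}Y-\{e^{-r_a|x|},Y\}+Y=2\kappa a\big(\{|x|,Y\}-\D Y\big)+O(a^2).
\]
If $X,Y,Z=O(1)$ have entries free from $W$, then $\tau(X\zeta Z)=\tau(X\tau(\zeta)Z)$ and
\[
\tau(X\zeta Y\zeta^*Z)=\tau\big(X\,\tau(\zeta\,\tau(Y)\,\zeta^*)\,Z\big)+\tau\big(X\tau(\zeta)(Y-\tau(Y))\tau(\zeta^*)Z\big).
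\]
The last term is $O(a^2)$.

Step 3. Let $\bar R=\tau(2Q-1)$ and $\Sigma=\kappa a(\{|x|,\bar R\}-\D\bar R)$. The first two steps give
\[
\tau(Q_+)=\tau(Q)+\tau(Q\Sigma Q^\perp)+O(a^{3/2}),\qquad\tau(Q_-)=\tau(Q)+\tau(Q^\perp\Sigma Q)+O(a^{3/2}).
\]
The difference is $[\tau(Q),\Sigma]+O(a^{3/2})$. By Lemma~\ref{lem:Gauss}, $\bar R^2=1$, so $\{|x|,\bar R\}$ commutes with $\bar R$. Thus $2\tau(Q_+-Q_-)=\kappa a[\D\bar R,\bar R]+O(a^{3/2})$. Finally, $\bar R=R_t^\eps+O(a^{1/2})$ by Step 1.
\end{proof}

\section{Scaling limit of the vacuum}\label{s:vac}

We say that an operator $K$ on $\ell^2(a\Z)\otimes\CC^2$ has momentum $P$ and symbol $K(p)$ if it maps $e^{ip_-x}v$ to $e^{ip_+x}K(p)v$. On symbols, $\D$ acts as $\sqrt{-\partial_p^2}$, so our two uses of this letter agree. The block norms of such an operator depend only on $i-j$. Consequently, if $K=O(a^r)$, then $K(p)$ and each of its derivatives are $\lesssim a^r$, uniformly in $p$. For symbols, $O(a^r)$ will have this meaning.

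For $v\in\CC$, put $R[v]=\re v\,\sigma_3+\im v\,\sigma_1$. Then
\begin{equation}\label{eq:cliff}
R[u]R[v]=\re(\bar uv)+\im(\bar uv)\,\sigma_3\sigma_1 .
\end{equation}
We denote by $\chi_\varrho=\chi(\cdot/\varrho)$ a smooth cut-off, equal to $1$ on $[-\varrho,\varrho]$ and supported in $[-2\varrho,2\varrho]$.

\subsection{The discrete gap equation}

By \eqref{eq:hop}, the entries of $R_t^0$ are sums of Wilson loops, each path being closed by a spatial segment. Hence $R_t^0$ is independent of $t$ and has momentum $0$. We call its symbol $R_a(p)$. By \eqref{eq:T} and \eqref{eq:HF},
\begin{equation}\label{eq:stat}
a^{-1}(T^{-1}R_aT-R_a)=T^{-1}[h_a,R_a]=\kappa[\D R_a,R_a]+O(a^{1/2}).
\end{equation}

\begin{lemma}\label{lem:na}
We have $R_a=R[n_a]+O(a)$, where $n_a=O(1)$, $|n_a|=1$, $\re n_a\geq0$ and $n_a(-p)=\overline{n_a(p)}$. With $E_a=\re\big(\bar n_a(m+ip-\kappa\D n_a)\big)$,
\begin{equation}\label{eq:gapa}
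(E_a+\kappa\D)n_a-(m+ip)\lesssim a^{1/2}\qquad\text{for }|p|\leq a^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Complex conjugation and conjugation by $\sigma_3$ both fix $\Gamma_0^\pm$ and exchange $\Gamma_1^+$ with $\Gamma_1^-$. In the hopping expansion, each of them amounts to reflecting the path in $x$. Hence $R_a(p)$ is real, and $R_a(-p)=\sigma_3R_a(p)\sigma_3$.

Next, consider the time-reflected field $\tilde V_t=V_{-t}^*$. The projections $V_t^*Q_tV_t$ are intertwined by the steps $V_{t+a}^*T$, and the adjoints of these steps are the steps $T\tilde V^*_{-t-a}$. Taking adjoints in the decay estimates of Proposition~\ref{prop:G} and Lemma~\ref{lem:Q}, we see that the projections of the reflected field are $\tilde Q_t=(V_{-t}^*Q_{-t}V_{-t})^*$. The reflected field has the same Wilson loops. Thus $R_a^*=T^{-1}R_aT$, and $R_a^*-R_a=O(a)$ by \eqref{eq:stat}.

We have $R_a^2=1$, and $\re(\sigma_3R_a)\geq0$ by Lemma~\ref{lem:Q}. So $R_a(p)\neq\pm1$, and $R_a(p)$ is traceless. We can write $R_a=R[v]+r\sigma_3\sigma_1$, with $r=O(a)$ real, $|v|^2=1+r^2$ and $\re v\geq0$. Put $n_a=v/|v|$. By \eqref{eq:ha} and \eqref{eq:stat}, we have $[h-\kappa\D R_a,R_a]\lesssim a^{1/2}$ for $|p|\leq a^{-1/4}$. In view of \eqref{eq:cliff}, this is \eqref{eq:gapa}.
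\end{proof}

\subsection{Convergence}

The gap equation is a half-harmonic map equation with a potential, and $n_a$ takes its values in a half-circle. We adapt a uniqueness argument for harmonic maps into a hemisphere \cite{SS}.

\begin{proposition}\label{prop:conv}
There is a smooth solution $n$ of $(E+\kappa\D)n=m+ip$, with $|n|=1$ and $E$ real, which is independent of the action, and such that for every $k\geq0$,
\begin{equation}\label{eq:rate}
\partial_p^k(n_a-n)\lesssim a^{1/10}\qquad\text{for }|p|\leq a^{-1/8}.
\end{equation}
\end{proposition}

\begin{proof}
Step 1. Let $I=[-a^{-1/4},a^{-1/4}]$. On $I$ we have $E_a\lesssim a^{-1/4}$. The positive function $u=\re n_a+a^{1/2}$ therefore satisfies $(E_a+\kappa\D)u\geq m/2$ on $I$. By \eqref{eq:gsr},
\begin{equation}\label{eq:pos}
\ip{f,(E_a+\kappa\D)f}\geq\tfrac m4\|f\|^2\qquad\text{for }f\in C_c^\infty(I).
\end{equation}
By \eqref{eq:gapa}, $E_an_a-ip\lesssim1$ on $I$. So $|E_a|\geq|p|/2$ on the two intervals $I\cap\{|p|\geq|\log a|^C\}$. Testing \eqref{eq:pos} on bumps of unit width shows that $E_a$ is positive on both. Hence $n_a-i\operatorname{sgn}p\lesssim\ip p^{-1}$ on $I$.

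Step 2. Let $a/2\leq a'\leq a$ and $y=n_a-n_{a'}$, where $n_{a'}$ may come from another action. Identify $\CC$ with the Euclidean plane. Then $n_a\cdot y=-n_{a'}\cdot y=|y|^2/2$. Subtracting the two equations \eqref{eq:gapa}, we get
\[
y\cdot\big(\tfrac12(E_a+E_{a'})+\kappa\D\big)y\lesssim a^{1/2}\qquad\text{on }I.
\]
Multiply by $\chi_\varrho^2$, with $\varrho=a^{-1/8}$, and integrate. By \eqref{eq:gsr} and \eqref{eq:pos},
\[
\|\chi_\varrho y\|^2\lesssim a^{1/2}\varrho+\iint\frac{(\chi_\varrho(p)-\chi_\varrho(k))^2}{(p-k)^2}\,|y(p)||y(k)|\,\dd p\,\dd k .
\]
By Step 1, $\int_I|y|\lesssim1$. The region $I\times I$ thus contributes $\lesssim\varrho^{-2}$, and its complement contributes $\lesssim a^{1/4}$. So $\|\chi_\varrho y\|\lesssim a^{1/8}$. All the derivatives of $\chi_\varrho y$ are $\lesssim1$, and interpolation gives $\partial^k(\chi_\varrho y)\lesssim a^{1/10}$.

Summing along $a,a/2,a/4,\dots$ proves the convergence, the rate, and the independence of the action. Since $|n_a|=1$, formula \eqref{eq:D} allows us to pass to the limit in \eqref{eq:gapa}.
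\end{proof}

\subsection{Properties of the limit}

We write $H^\infty=\bigcap_kH^k(\R)$, and $\Hi$ for the Hilbert transform.

\begin{lemma}\label{lem:theta}
We have $n=e^{i\theta}$, where $\theta$ is odd and $|\theta|<\pi/2$, and $E+\kappa\D\geq m$ as a quadratic form. Moreover, $\ip pn'\in H^\infty$, and $E-\ip p$ is bounded together with all its derivatives. As $p\to\pm\infty$,
\begin{equation}\label{eq:asym}
\theta\to\pm\frac\pi2,\qquad\theta'\sim\frac m{p^2},\qquad\cos\theta\sim\frac m{|p|},\qquad E=|p|+\frac{m^2-\lambda/\pi+o(1)}{2|p|}.
\end{equation}
Finally, we have the exact identity
\begin{equation}\label{eq:E2}
E^2=p^2+m^2-\lambda/\pi+\kappa^2\theta'^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $u=\re n\geq0$ satisfies $(E+\kappa\D)u=m$. At a zero of $u$ the left-hand side would be nonpositive, so $u>0$. Then \eqref{eq:gsr} gives $E+\kappa\D\geq m/u\geq m$.

Apply \eqref{eq:rate} with $a^{-1/8}$ comparable to $\ip p$. We find that the derivatives of $n$, and hence those of $\D n$, grow at most like powers of $\log(2+|p|)$. As in Step 1 above, $E>0$ for large $|p|$. There we have
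\[
n=v/|v|,\qquad E=|v|,\qquad\theta'=\im(v'/v),\qquad\text{with }v=m+ip-\kappa\D n .
\]
It follows that $n\to\pm i$ and that $n'\in H^\infty$. Hence $\D n=\Hi n'\in H^\infty$, and the formula for $\theta'$ now gives $pn'\in H^\infty$. By \eqref{eq:Hp}, $p\,\D n=2i/\pi+\Hi(pn')$. Thus $p\,\D n\to2i/\pi$ and $p\,(\D n)'\to0$. This yields \eqref{eq:asym} and the bounds on $E$.

Since $n'\cdot n=0$, the gap equation gives $\kappa\,n'\cdot\D n=(m+ip)\cdot n'$. By \eqref{eq:Cotlar} and \eqref{eq:Hp},
\[
\kappa^2\big(|\D n|^2-\theta'^2\big)=2\kappa\,\Hi\big((m+ip)\cdot n'\big)=2\kappa\,(m+ip)\cdot\D n-4\kappa/\pi .
\]
Inserting this in $E^2=|m+ip-\kappa\D n|^2$ proves \eqref{eq:E2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vac}]
By Lemma~\ref{lem:Q}, the symbol of $\tau(G(0,0))$ is $\frac12(R_a-\sigma_3)$. We conclude by Propositions~\ref{prop:N} and~\ref{prop:conv} and Lemmas~\ref{lem:na} and~\ref{lem:theta}.
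\end{proof}

\section{Scaling limit of the correlation functions}\label{s:corr}

We now differentiate \eqref{eq:HF} with respect to $\eps$. We first describe the operator which appears in the limit.

\subsection{The Bars--Green operator}

Put $R=R[n]$ and $H=h-\kappa\D R=ER$. If $X$ is a symbol of momentum $P$ and $F$ is a symbol of momentum $0$, the products $FX$ and $XF$ stand for $F_+X$ and $XF_-$. Commutators and anticommutators are understood in the same way. The linearization of $[h-\kappa\D R,R]$ is
\begin{equation}\label{eq:L}
LX=[H,X]-\kappa[\D X,R].
\end{equation}
We use the scalar product $\ip{X,Y}=\int\tr(X^*Y)\,\dd p$. We call $X$ \emph{tangent} if $\{R,X\}=0$. The orthogonal projection onto tangent symbols is $\Pi X=\frac12(X-RXR)$. On tangent symbols,
\[
L=\cJ\cE,\qquad\text{where}\quad\cJ X=RX,\quad\cE=\Pi\,(E_++E_-+2\kappa\D)\,\Pi .
\]
The operator $\cJ$ is a self-adjoint involution, and $\cE\geq2m$ by Lemma~\ref{lem:theta}.

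By \eqref{eq:cliff}, the tangent symbols are the $X=fe_1+ge_2$, where
\[
e_1=R[ie^{i\alpha}]/\sqrt2,\qquad e_2=\cJ e_1=(\sin\delta+\cos\delta\,\sigma_3\sigma_1)/\sqrt2 .
\]
These are unit vectors in two fixed orthogonal planes of $M_2(\R)$. In the coordinates $(f,g)$, the operator $\cJ$ exchanges $f$ and $g$, and $\cE=\cE^\alpha\oplus\cE^\delta$. Thus $LX=\omega X$ is the system \eqref{eq:BG}.

\begin{lemma}\label{lem:spec}
The operator $\cE$ is self-adjoint on the domain $\mathcal V=\{X\text{ tangent}:X',\ip pX\in L^2\}$, and it has compact resolvent. In the coordinates $(f,g)$, it depends on $P$ through a bounded perturbation which is smooth in norm.

There are numbers $0<\omega_0\leq\omega_1\leq\cdots\to\infty$ and real eigenvectors $X_n=(f_n,g_n)$ with $LX_n=\omega_nX_n$ and $\ip{X_k,\cJ X_n}=\delta_{kn}$. Together with the $X_n^-=(f_n,-g_n)$, they form an $\cE$-orthogonal basis of the form domain. Every eigenvector $X$ satisfies $\ip p^2X\in H^\infty$.
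\end{lemma}

\begin{proof}
By \eqref{eq:D}, $\cE^\beta-E_+-E_--2\kappa\D$ has the kernel $\frac{2\kappa}\pi\big(1-\cos(\beta(p)-\beta(k))\big)(p-k)^{-2}$. This kernel and each of its derivatives in $p,k,P$ are bounded by $C\ip{p-k}^{-2}$. Hence $\cE^\beta$ differs from $2(\ip p+\kappa\D)$ by an operator which is bounded on every $H^k$ and smooth in $P$. The first statements follow from Lemma~\ref{lem:dom}.

The operator $\cE^{-1}\cJ$ is compact, injective and self-adjoint on the form domain with the scalar product given by $\cE$. It anticommutes with $(f,g)\mapsto(f,-g)$. This gives the basis.

Differentiating the eigenvalue equation and using Lemma~\ref{lem:dom} repeatedly, we get $\ip pX\in H^\infty$. Then $p\,\D X=\Hi(pX')\in H^\infty$ by \eqref{eq:Hp}. The equation $(E_++E_-)X=\omega\cJ X-2\kappa\Pi\D X$ now gives $\ip p^2X\in H^\infty$.
\end{proof}

For real $\xi$, the operator $\cE-i\xi\cJ$ has real part at least $2m$. Its inverse therefore has norm at most $1/(2m)$, and
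\begin{equation}\label{eq:res}
(\cE-i\xi\cJ)^{-1}Y=\sum_n\frac{\ip{X_n,Y}}{\omega_n-i\xi}\,X_n+\sum_n\frac{\ip{X_n^-,Y}}{\omega_n+i\xi}\,X_n^- .
\end{equation}

\subsection{Convergence}

Let $\hat w(p)=\int w(x)e^{-ipx}\dd x$, so that $\hat\delta_0=1$. The symbol of $b$ is $\hat w'_a(p_-)$. By Poisson summation, $|\hat w_a-\hat w|\leq Ca$ for $|p|\leq\frac{3\pi}{2a}$. The symbols $\Pi\hat w_+^*$ and $\Pi\hat w'_-$ are bounded by $C\ip p^{-2}$. For the profile $\delta_0$, this follows from \eqref{eq:asym}.

Let $Y_t$ be the symbol of $\partial_\eps R_t^\eps|_{\eps=0}$, which has momentum $P$. By Lemma~\ref{lem:eps} and Proposition~\ref{prop:G}, $Y_t$ and each of its derivatives are $\lesssim e^{-c|t|}$. By Proposition~\ref{prop:N}, for $t>0$,
\begin{equation}\label{eq:CY}
C^a_{w,w'}(t,P)=-\frac1{4\pi}\int_{-\pi/a}^{\pi/a}\tr\big(\hat w_a(p_+)Y_t(p)\big)\,\dd p .
\end{equation}
We use this formula to define the left-hand side for all $t\in a\Z$.

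\begin{proposition}\label{prop:corr}
For all $\xi\in\R$,
\[
a\sum_{t\in a\Z}e^{i\xi t}\,C^a_{w,w'}(t,P)-\frac1{2\pi}\big\langle\Pi\hat w_+^*,(\cE-i\xi\cJ)^{-1}\Pi\hat w'_-\big\rangle\lesssim a^{1/40}\ip\xi^2 .
\]
\end{proposition}

\begin{proof}
Step 1. We linearize. Differentiating Proposition~\ref{prop:HF} gives $\{R_a,Y_t\}=0$ and
\[
T^{-1}\big(Y_{t+a}-1_{t=-a}[b,R_a]\big)T=Y_t+\kappa a\big([\D Y_t,R_a]+[\D R_a,Y_t]\big)+r_t .
\]
Cauchy's estimate gives $r_t\lesssim a^{3/2}$, and the equation itself gives $r_t\lesssim e^{-c|t|}$. Hence $\sum_t|r_t|\lesssim a^{1/2}$. The symbol $Z=a\sum_te^{i\xi t}Y_t$ therefore satisfies $Z=O(1)$, $\{R_a,Z\}=0$, and
\begin{equation}\label{eq:Z}
\frac{e^{-i\xi a}T^{-1}ZT-Z}a-e^{-i\xi a}T^{-1}[b,R_a]T-\kappa[\D Z,R_a]-\kappa[\D R_a,Z]\lesssim a^{1/2}.
\end{equation}

Step 2. We show that high momenta do not contribute. By \eqref{eq:ha}, \eqref{eq:stat} and Lemma~\ref{lem:na}, the symbol $R_a$ is within distance $\lesssim\ip p^{-1}$ of $h_a/|h_a|$ or of its opposite, for $|p|\leq\frac{3\pi}{2a}$. By continuity, the sign is locally constant for $|p|\geq|\log a|^C$. In particular $R_a(p_+)-R_a(p_-)\lesssim\ip p^{-1}$ for $|p|\leq\pi/a$.

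Since $|T(p_\pm)-T(p)|\leq Ca$, equation \eqref{eq:Z} gives $h_a(p)Z-Zh_a(p)\lesssim\ip\xi$. Hence $[R_a,Z]\lesssim\ip\xi/\ip p$. As $\{R_a,Z\}=0$, we get $Z\lesssim\ip\xi/\ip p$. It follows that
\[
\tr\big(\hat w_a(p_+)Z\big)\lesssim\ip\xi\ip p^{-2}\qquad\text{for }|p|\leq\pi/a .
\]
For a smooth profile, this comes from the decay of $\hat w_a$. For $w=\delta_0$, it comes from the identity $2\tr Z=\tr\big((1-R_a(p_-)R_a(p_+))Z\big)$. Let $\varrho=a^{-1/20}$. Inserting $\chi_\varrho$ in $\int_{-\pi/a}^{\pi/a}\tr(\hat w_a(p_+)Z)$ thus produces an error $\lesssim\ip\xi/\varrho$.

Step 3. We pass to the limit at low momenta. On the support of $\chi_\varrho$, the difference $R_a-R$, its derivative and $\D(R_a-R)$ are $\lesssim a^{1/10}$, by \eqref{eq:rate} and \eqref{eq:D}. On this set, \eqref{eq:ha} and \eqref{eq:Z} therefore give
\[
(L-i\xi)Z-[\hat w'_-,R]\lesssim a^{1/10}\ip\xi^2 .
\]
On the same set, $Z-\Pi Z=\frac12R\{R-R_a,Z\}$ and its derivative are $\lesssim a^{1/10}$. Finally, by \eqref{eq:D}, the commutator $\D(\chi_\varrho Z)-\chi_\varrho\D Z$ is $\lesssim\varrho^{-1}$ everywhere, and $\lesssim\varrho/p^2$ for $|p|\geq4\varrho$. Its $L^2$ norm is thus $\lesssim\varrho^{-1/2}$. Altogether,
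\[
\big\|(L-i\xi)(\chi_\varrho\Pi Z)-[\hat w'_-,R]\big\|_{L^2}\lesssim\big(a^{1/10}\varrho^{3/2}+\varrho^{-1/2}\big)\ip\xi^2\lesssim a^{1/40}\ip\xi^2 .
\]
Now $[\hat w'_-,R]=-2\cJ\Pi\hat w'_-$. So $\chi_\varrho\Pi Z$ is within $L^2$ distance $\lesssim a^{1/40}\ip\xi^2$ of $-2(\cE-i\xi\cJ)^{-1}\Pi\hat w'_-$. Since $\int\chi_\varrho\tr(\hat w_a(p_+)Z)$ differs from $\ip{\Pi\hat w_+^*,\chi_\varrho\Pi Z}$ by an amount $\lesssim a^{1/10}\varrho$, the result follows from \eqref{eq:CY}.
\end{proof}

\section{Lorentz covariance}\label{s:boost}

The lattice plays no further role. In this section we find how the eigenvalues, and the charges
\[
j(X)=\int\tr X\,\dd p=\sqrt2\int g\sin\delta\,\dd p,
\]
depend on $P$. A prime denotes $\partial_p$, and a dot denotes $\partial_P$.

\begin{proposition}\label{prop:boost}
There are constants $\mu_n>0$ such that $\omega_n(P)=\sqrt{P^2+\mu_n^2}$ for all $P$. For each $\mu$, the quantity $P^{-2}\sqrt{P^2+\mu^2}\sum_{n:\mu_n=\mu}j(X_n)^2$ does not depend on $P>0$.
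\end{proposition}

We start with the Ward identities of the vector and axial currents.

\begin{lemma}\label{lem:Ward}
We have $\cE^\alpha\sin\delta=P\cos\alpha$ and $\cE^\delta\cos\alpha=P\sin\delta+2m\cos\delta$.
\end{lemma}

\begin{proof}
We have $n_+-n_-=2ie^{i\alpha}\sin\delta$ and $n_++\bar n_-=2e^{i\delta}\cos\alpha$. By the gap equation,
\begin{align*}
(E_++E_-+2\kappa\D)(n_+-n_-)&=2iP-(E_+-E_-)(n_++n_-),\\
(E_++E_-+2\kappa\D)(n_++\bar n_-)&=4m+2iP-(E_+-E_-)(n_+-\bar n_-).
\end{align*}
Take the component of the first line along $ie^{i\alpha}$, and of the second along $e^{i\delta}$.
\end{proof}

Formally, a boost is the flow generated by the energy density weighted by $x$. Its linearization is $\partial_P\circ L+\cB$, where
\[
\cB X=\tfrac12\{H,X'\}+\tfrac12\{U,R'\},\qquad U=-\kappa\D X .
\]
We only need the commutation relation of this operator with $L$, which we now prove directly. The derivative $\dot L$ is taken in \eqref{eq:L} at fixed $X$, whereas $\dot\cE$ is taken at fixed $(f,g)$.

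\begin{lemma}\label{lem:comm}
Let $X$ be tangent, with $\ip p^2X\in H^\infty$. Then $(\dot L+\cB)LX-L\cB X=PX$.
\end{lemma}

\begin{proof}
We have $\dot LX=\frac12\{H',X\}-\frac12\{U,R'\}$, and therefore $(\dot L+\cB)Y=\frac12\{H,Y\}'$ for every $Y$. The relations $[H,R]=0$ and $\{H,R'\}=0$ give
\[
\{H,LX\}=[H^2,X]+[\{H,U\},R],\qquad
2L\cB X=[H^2,X']+[\{H,U\},R']-2\kappa[\D\cB X,R].
\]
Hence
\[
2(\dot L+\cB)LX-2L\cB X=[(H^2)',X]+[\Xi',R],\qquad\Xi=\{H,U\}+2\kappa\Hi\cB X .
\]
Substitute $H=h-\kappa\Hi R'$ and $U=-\kappa\Hi X'$ in $\Xi$. The terms containing $h$ cancel by \eqref{eq:Hp}, since $\int X'=0$. By \eqref{eq:Cotlar}, the other terms give
\[
\Xi=\kappa^2\big(\{\Hi R',\Hi X'\}-\Hi\{\Hi R',X'\}-\Hi\{R',\Hi X'\}\big)=\kappa^2\{R',X'\}.
\]
By \eqref{eq:E2}, $(H^2)'=2p+\kappa^2(R'^2)'$, and we have $[p,X]=PX$. It remains to show that
\[
[(R'^2)',X]+[\{R',X'\}',R]=0 .
\]
This expression is the upper right block of $[(\mathbf R'^2)',\mathbf R]$, where $\mathbf R=\left(\begin{smallmatrix}R_+&X\\0&R_-\end{smallmatrix}\right)$. Since $X$ is tangent, $\mathbf R^2=1$. Differentiating this three times gives $(\mathbf R'^2)'=-\frac13\{\mathbf R''',\mathbf R\}$, which commutes with $\mathbf R$.
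\end{proof}

\begin{lemma}\label{lem:frame}
Let $X,Y$ be real eigenvectors of $L$ with eigenvalue $\omega$. Then $\Pi\cB X=\cB X+\omega\dot\Pi X$ belongs to $\mathcal V$, and
\begin{gather}
(L-\omega)\Pi\cB X=\omega\cJ\dot\cE X-PX,\label{eq:b1}\\
\ip{\cJ Y,\cB X}+\ip{\cJ X,\cB Y}=-\ip{Y,\dot\cE X},\label{eq:b2}\\
P\int\tr\cB X\,\dd p=-\omega\,j(X).\label{eq:b3}
\end{gather}
\end{lemma}

\begin{proof}
The vectors $\dot e_1,\dot e_2$ are orthogonal to the tangent space. So the derivative of $X$ at fixed $(f,g)$ is $\dot\Pi X=\frac14(R'RX+RXR')$, and $\Pi\dot\Pi X=0$. Differentiating $\{R,X\}=0$ in $P$ and in $p$ gives $\{R,\dot\Pi X\}=-\frac12[R',X]$ and $\{R,X'\}=-\{R',X\}$. The latter implies
\[
2\{R,\cB X\}=[R',[H,X]]+[R',[U,R]]=\omega[R',X].
\]
Thus $\cB X+\omega\dot\Pi X$ is tangent, and equals $\Pi\cB X$. It is in $\mathcal V$ by Lemma~\ref{lem:spec}.

Differentiating $LX=\cJ\cE X$ at fixed $(f,g)$ gives $\cJ\dot\cE X=\Pi(\dot LX+L\dot\Pi X)$. Applying $\Pi$ to Lemma~\ref{lem:comm} then yields \eqref{eq:b1}.

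An integration by parts gives
\[
\ip{\cJ X,\cB X}=-\tfrac14\int(E_+'-E_-')\tr(X^*X)\,\dd p-2\kappa\ip{\dot\Pi X,\D X}=-\tfrac12\ip{X,\dot\cE X},
\]
and \eqref{eq:b2} follows by polarization. Since $H'=\sigma_1-\kappa\D R'$, another integration by parts gives $\int\tr\cB X=-\int\tr(\sigma_1X)=-\sqrt2\int f\cos\alpha$. By Lemma~\ref{lem:Ward},
\[
P\int f\cos\alpha=\int(\cE^\alpha f)\sin\delta=\omega\int g\sin\delta ,
\]
which proves \eqref{eq:b3}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boost}]
Step 1. Take the scalar product of \eqref{eq:b1} with $\cJ Y$. Since $\cE Y=\omega\cJ Y$, the left-hand side disappears, and
\begin{equation}\label{eq:virial}
\omega\ip{Y,\dot\cE X}=P\ip{Y,\cJ X}.
\end{equation}
By the min-max principle, $\omega_n$ is a locally Lipschitz function of $P$. Let $P_0$ be a point of differentiability, and work in the coordinates $(f,g)$. The vectors $X_n(P)$ are locally bounded in $\mathcal V$. Along some sequence $P\to P_0$, they converge in $L^2$ to an eigenvector $X$ with $\ip{X,\cJ X}=1$. The identity
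\[
\ip{X,(\cE_P-\cE_{P_0})X_n(P)}=(\omega_n(P)-\omega_n(P_0))\ip{X,\cJ X_n(P)}
\]
gives $\dot\omega_n=\ip{X,\dot\cE X}$. By \eqref{eq:virial}, $\omega_n\dot\omega_n=P$ almost everywhere. This proves the first statement, with $\mu_n=\omega_n(0)$.

Step 2. The multiplicity of $\omega=\sqrt{P^2+\mu^2}$ is thus independent of $P$. Using Riesz projections, choose a real $\cJ$-orthonormal basis $(X_i)$ of the eigenspace which is a smooth function of $P$ with values in $\mathcal V$. Let $\nabla X_i=\dot f_ie_1+\dot g_ie_2$, and
\[
Y_i=\dot\omega X_i+\omega\nabla X_i+\Pi\cB X_i .
\]
We have $(L-\omega)\nabla X_i=(\dot\omega-\cJ\dot\cE)X_i$. With \eqref{eq:b1}, this gives $(L-\omega)Y_i=0$. Hence $Y_i=\sum_kc_{ik}X_k$, where $c_{ik}=\ip{\cJ X_k,Y_i}$. By \eqref{eq:b2} and \eqref{eq:virial}, $c_{ik}+c_{ki}=\dot\omega\,\delta_{ik}$.

Put $j_i=j(X_i)$, so that $\partial_Pj_i=j(\nabla X_i)+\int\tr\dot\Pi X_i$. By \eqref{eq:b3}, $j(Y_i)=\partial_P(\omega j_i)-\omega j_i/P$. Multiply by $j_i$ and sum. For $r=\sum_ij_i^2$, we obtain
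\[
\dot\omega r+\tfrac12\omega\dot r-\omega r/P=\tfrac12\dot\omega r .
\]
This says that $\omega r/P^2$ is constant.
\end{proof}

\section{The infinite momentum limit}\label{s:IMF}

It remains to compute the constants of Proposition~\ref{prop:boost}, which we do by letting $P\to\infty$. In this section, constants do not depend on $P$. We use the momentum fraction $x=\frac12+p/P$, so that $p_+=Px$ and $p_-=-P(1-x)$. For a real $X=(f,g)\in\mathcal V$, put
\[
u(x)=\sqrt{2P}f(p),\qquad v(x)=\sqrt{2P}g(p),\qquad q_P(X)=2P\ip{X,(\cE-P\cJ)X}.
\]
Then $\ip{X,\cJ X}=\int uv\,\dd x$.

\begin{proposition}\label{prop:Gamma}
The forms $q_P$ converge to $q$ in the following sense.
\begin{enumerate}
\item If $u=v=\varphi\in C_c^\infty(0,1)$, then $q_P(X)\to q(\varphi)$.
\item If $q_P(X_P)$ is bounded along a sequence $P\to\infty$, then along a subsequence $u_P$ and $v_P$ converge in $L^2(\R)$ to the same function $\varphi$, supported in $[0,1]$. Along this subsequence, $q(\varphi)\leq\liminf q_P(X_P)$ and $P^{-1/2}j(X_P)\to\int\varphi$.
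\end{enumerate}
\end{proposition}

The difficulty is at $x=0$ and $x=1$, where one of the two quarks is slow and $E$ may be negative. We use the Ward identities to write $\cE-P\cJ$ as a sum of squares, up to a small error. We write $\Delta F=F(p)-F(k)$.

\begin{lemma}\label{lem:angles}
For large $P$, the following holds.
\begin{enumerate}
\item We have $0<\delta<\pi/2$, and $cP/(p^2+P^2)\leq\sin\delta\leq\cos\alpha$.
\item We have $\cos\delta\geq c/\big(1+(P/2-|p|)_+\big)$.
\item If $\cos\Delta\alpha<0$, then $|p-k|\geq c(|p|+P)$.
\item We have $\int|\sin\alpha|\sin\delta\,\dd p\leq C\log P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\delta$ is even and $\alpha$ is odd, so we may take $p\geq0$. By \eqref{eq:asym}, $\theta(k)\geq\theta(k')$ whenever $k\geq\max(k',P/4)$. Hence $2\delta\geq\theta(p+P/2)-\theta(p+P/4)\geq cP/(p+P)^2$. Also $|\alpha|+\delta=\max|\theta_\pm|<\pi/2$. This proves item 1.

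For $p\leq P/2$, item 2 follows from $2\cos\delta\cos\alpha=\cos\theta_++\cos\theta_-$. For $p\geq P/2$, it follows from $\inf_{[0,\infty)}\theta>-\pi/2$.

We have $2\alpha=\theta(P/2+p)-\theta(P/2-p)\geq0$, and $\alpha$ is small for $p\leq P/4$. So $|\Delta\alpha|>\pi/2$ forces $p$ and $k$ to have opposite signs, with $\max(|p|,|k|)\geq P/4$. This is item 3. Item 4 follows from $2\sin\alpha\sin\delta=\cos\theta_--\cos\theta_+$ and \eqref{eq:asym}.
\end{proof}

\begin{lemma}\label{lem:sos}
For a real $X\in\mathcal V$, let $F=f/\sin\delta$, $G=g/\cos\alpha$ and $y=f-G\sin\delta$. Set
\begin{align*}
I_1&=P\int\frac{\cos\alpha}{\sin\delta}\,y^2\,\dd p,\qquad\qquad I_2=2m\int\frac{\cos\delta}{\cos\alpha}\,g^2\,\dd p,\\
I_3^\pm&=\frac\kappa\pi\iint\max(\pm\cos\Delta\alpha,0)\,\sin\delta(p)\sin\delta(k)\,\frac{(\Delta F)^2}{(p-k)^2}\,\dd p\,\dd k,\\
I_4&=\frac\kappa\pi\iint\cos\Delta\delta\,\cos\alpha(p)\cos\alpha(k)\,\frac{(\Delta G)^2}{(p-k)^2}\,\dd p\,\dd k .
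\end{align*}
For large $P$, all the integrands are nonnegative, and
\[
\ip{X,(\cE-P\cJ)X}\geq\Big(1-\frac{C\log P}P\Big)(I_1+I_2)+I_3^++I_4 .
\]
\end{lemma}

\begin{proof}
Nonnegativity follows from item 1 of Lemma~\ref{lem:angles}. By density and Fatou's lemma, we may assume $f,g\in C_c^\infty$. Apply \eqref{eq:gsr} to the products $F\cdot(\sin\delta\,e_1)$ and $G\cdot(\cos\alpha\,e_2)$, and use Lemma~\ref{lem:Ward}. This gives the identity
\[
\ip{X,(\cE-P\cJ)X}=I_1+I_2+I_3^+-I_3^-+I_4 .
\]
Since $\cos\alpha>0$, we have $-\cos\Delta\alpha\leq|\sin\alpha(p)\sin\alpha(k)|$. Items 3 and 4 then give
\[
I_3^-\leq C\log P\int\frac{f^2}{(p^2+P^2)\sin\delta}\,\dd p .
\]
By item 1, $f^2\leq2y^2+2g^2\sin\delta/\cos\alpha$. The last integral is therefore at most $CP^{-1}\int y^2+2P^{-2}\int g^2/\cos\alpha$. Now $I_1\geq P\int y^2$, and $\cos\delta\geq c/P$ by item 2. So this is at most $C(I_1+I_2)/P$.
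\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Gamma}]
By \eqref{eq:asym}, we have, uniformly for $x$ in compact subsets of $(0,1)$,
\[
\alpha\to0,\qquad P\cos\delta\to\frac m{2x(1-x)},\qquad2P(E_++E_--P)\to\frac{m^2-\lambda/\pi}{x(1-x)},\qquad|\alpha'|+|\delta'|\leq CP^{-2}.
\]
By the last bound, the kernels found in the proof of Lemma~\ref{lem:spec} do not contribute in item 1. Hence
\[
q_P(X)\to(m^2-\lambda/\pi)\int\frac{\varphi^2}{x(1-x)}\,\dd x+\lambda\ip{\varphi,\D\varphi}=q(\varphi).
\]

For item 2, Lemma~\ref{lem:sos} shows that $PI_1$, $PI_2$, $PI_3^+$ and $PI_4$ are bounded. We have $2PI_2=2m\int P\frac{\cos\delta}{\cos\alpha}v^2\,\dd x$. By item 2 of Lemma~\ref{lem:angles}, $v$ is bounded in $L^2$, and the integral of $v^2$ outside $[\eps,1-\eps]$ is at most $C(\eps+1/P)$. The bound on $PI_4$ shows that $v/\cos\alpha$ is bounded in $H^{1/2}(\eps,1-\eps)$ for every $\eps>0$. So a subsequence of $v$ converges in $L^2(\R)$ to some $\varphi$ supported in $[0,1]$. The bound on $PI_1$ gives $\|u-v\sin\delta/\cos\alpha\|\leq C/P$. The ratio $\sin\delta/\cos\alpha$ is at most $1$ and tends to $1$ on $(0,1)$, so $u\to\varphi$ as well.

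By Fatou's lemma, the lower limit of $2PI_2$ is at least the first term of \eqref{eq:q}. The lower limits of $2PI_3^+$ and $2PI_4$ are each at least half of the second term. Finally, $P^{-1/2}j(X)=\int v\sin\delta\,\dd x$. For $|p|\geq P/2$ we have $\delta\leq C/(1+|p|-P/2)$, so $\sin\delta\to1_{(0,1)}$ in $L^2(\dd x)$. Thus $P^{-1/2}j(X)\to\int\varphi$.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:BG}]
By Proposition~\ref{prop:boost}, it suffices to show that $\mu_n=M_n$. Note that $q_P(X_n)=2P(\omega_n-P)\to\mu_n^2$.

In the basis $X_k,X_k^-$, the form $\cE-P\cJ$ is diagonal with positive entries $\omega_k\mp P$, and $\cJ$ is diagonal with entries $\pm1$. Any space of dimension $n+1$ contains a vector $X\neq0$ with no component along $X_0,\dots,X_{n-1}$. For this vector,
\[
q_P(X)\geq2P(\omega_n-P)\ip{X,\cJ X}.
\]
Apply this to the vectors with $u=v=\varphi$, where $\varphi$ runs over an $(n+1)$-dimensional subspace of $C_c^\infty(0,1)$. Item 1 of Proposition~\ref{prop:Gamma} and the min-max principle for $q$ give $\mu_n\leq M_n$.

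Conversely, apply item 2 to all the $X_n$, along a common subsequence. The limits $\tilde\varphi_n$ are orthonormal, and $q(\tilde\varphi_n)\leq\mu_n^2\leq M_n^2$. By induction on $n$, the variational characterization of $M_n^2$ forces equality, and forces $\tilde\varphi_n$ to be an eigenfunction of $\mathbf M^2$ with eigenvalue $M_n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The limits in \eqref{eq:Ca} exist by Proposition~\ref{prop:N}. Write a test function in $C_c^\infty(0,\infty)$ as a Fourier integral, and apply Proposition~\ref{prop:corr} and \eqref{eq:res}. The function $(\omega_n-i\xi)^{-1}$ is the Fourier transform of $1_{t>0}e^{-\omega_nt}$, while the terms with $X_n^-$ are supported in $t\leq0$. Together with Theorem~\ref{thm:BG}, this proves the convergence, with
\[
\ell_{n,P}(w)=\frac1{\sqrt{2\pi}}\int\tr\big(\hat w(p_+)X_n(p)\big)\,\dd p,\qquad
\ell'_{n,P}(w')=\frac1{\sqrt{2\pi}}\int\tr\big(X_n(p)^*\hat w'(p_-)\big)\,\dd p .
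\]
Bessel's inequality gives $\sum_n|\ell_{n,P}(w)\ell'_{n,P}(w')|/\omega_n<\infty$, so the series converges in $L^1(0,\infty)$ and for each $t>0$.

These coefficients depend only on $\theta$ and $E$, and hence not on the action. The $X_n$ are linearly independent, and the Fourier transforms of smooth profiles are dense in $L^2$. So each family of linear forms is linearly independent.

For $w=w'=\delta_0$, the coefficient of $e^{-\omega_nt}$ is $j(X_n)^2/(2\pi)$. Let $P>0$. By Proposition~\ref{prop:boost}, item 2 of Proposition~\ref{prop:Gamma} and the previous proof, we have for each eigenvalue $M^2$
\[
\frac{\sqrt{P^2+M^2}}{P^2}\sum_{n:M_n=M}j(X_n)^2=\sum_{n:M_n=M}\Big(\int_0^1\tilde\varphi_n\Big)^2=\sum_{n:M_n=M}\Big(\int_0^1\varphi_n\Big)^2 .
\]
This is \eqref{eq:current}. The case $P<0$ follows by reflection. For $P=0$, both sides vanish, because $\sin\delta=0$.
\end{proof}

\appendix

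\section{Classical results in harmonic analysis}

Let $\Hi f(p)=\frac1\pi\,\mathrm{p.v.}\int\frac{f(k)}{p-k}\,\dd k$. For a bounded smooth function $u$,
\begin{equation}\label{eq:D}
\D u(p)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{u(p)-u(k)}{(p-k)^2}\,\dd k .
\end{equation}
We have $\D e^{ipx}=|x|e^{ipx}$, and $\D u=\Hi u'$ when $u'\in L^2$. Let $u$ take values in a Euclidean space, and let $\chi\in C_c^\infty$ be real. Symmetrizing \eqref{eq:D} gives the ground state representation
\begin{equation}\label{eq:gsr}
\ip{\chi u,\D(\chi u)}=\int\chi^2\,u\cdot\D u\,\dd p+\frac1{2\pi}\iint\frac{(\chi(p)-\chi(k))^2}{(p-k)^2}\,u(p)\cdot u(k)\,\dd p\,\dd k .
\end{equation}
If $\ip pf\in L^2$, then
\begin{equation}\label{eq:Hp}
\Hi(pf)=p\,\Hi f-\frac1\pi\int f .
\end{equation}
For $f,g\in H^\infty$, Cotlar's identity reads
\begin{equation}\label{eq:Cotlar}
\Hi f\,\Hi g-fg=\Hi(f\,\Hi g+g\,\Hi f).
\end{equation}

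\begin{lemma}\label{lem:dom}
If $u\in L^2$ and $(\ip p+\kappa\D)u\in L^2$, then
\[
\|u'\|+\|\ip pu\|\leq C\|(\ip p+\kappa\D)u\|+C\|u\| .
\]
Consequently, $\ip p+\kappa\D$ is self-adjoint on $\{u:u',\ip pu\in L^2\}$, it has compact resolvent, and $C_c^\infty$ is a core.
\end{lemma}

\begin{proof}
Suppose first that $u\in H^1$ has compact support. Formula \eqref{eq:gsr} then holds with $\chi=\ip p^{1/2}$, and the kernel of its last term is at most $1/(|p|+|k|)$. By Hilbert's inequality, $\re\ip{\ip pu,\D u}\geq-C\|u\|^2$, and the estimate follows by expanding the square.

In general, $[\D,\chi_\varrho]$ has norm at most $C/\varrho$ on $L^2$, as one sees by Fourier transform. Hence $\chi_\varrho u\in H^1$. Apply the first case to $\chi_\varrho u$, and let $\varrho\to\infty$.
\end{proof}

\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Section\\
\midrule
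$a,\ m,\ \lambda,\ \kappa$ & Mesh, quark mass, coupling, $\lambda/4$ & 1\\
$\Dir$ & Wilson--Dirac operator & 1\\
$q,\ M_n^2,\ \varphi_n$ & 't Hooft form, its eigenvalues and eigenfunctions & 1\\
$\theta,\ E,\ \alpha,\ \delta$ & Solution of the gap equation, $\frac12(\theta_+\pm\theta_-)$ & 1\\
$\lesssim$ & Inequality up to a power of $|\log a|$ & 2\\
$V_t,\ G(t,t')$ & Time-like links, quark propagator & 2\\
$T,\ Q_t$ & Transfer matrix, projection onto decaying solutions & 3\\
$\D$ & Multiplication by $|x-y|$, or $\sqrt{-\partial_p^2}$ & 4\\
$R_a,\ R$ & Discrete and continuum vacuum & 5, 6\\
$L=\cJ\cE,\ \omega_n,\ X_n$ & Bars--Green operator, its eigenvalues and eigenvectors & 6\\
$\cB,\ j$ & Part of the boost generator, charge & 7\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
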